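\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}

\title{Independence numbers of Johnson graphs on a polynomial ground set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Erd\H{o}s--S\'os problem asks for the independence number of the graph $J(n,k,t)$, in which two $k$-subsets of an $n$-set are adjacent if they share exactly $t$ points.
Frankl and F\"uredi proved that the answer is $\binom{n-t-1}{k-t-1}$ if $k\geq 2t+2$ and $n$ is at least doubly exponential in $k$.
For $n$ polynomial in $k$ this was known only when $t$ is below $\sqrt{k}$.

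We solve the problem for all $t\leq(1/2-\varepsilon)k$ and $n\geq k^{50/\varepsilon}$, provided that $k>k_0(\varepsilon)$. The constant $1/2$ is optimal.
\end{abstract}

\section{Introduction}

Let $0\leq t<k\leq n$. The vertices of the \textit{generalized Johnson graph} $J(n,k,t)$ are the $k$-subsets of $[n]$, and two of them are adjacent if they have exactly $t$ common points.
In the \textit{generalized Kneser graph} $K(n,k,t)$ they are adjacent if they have at most $t$ common points.
We write $\alpha[G]$ for the largest number of pairwise nonadjacent vertices of a graph $G$.

A \textit{star} consists of all $k$-sets containing a fixed $(t+1)$-set. It is independent in both graphs and has $\binom{n-t-1}{k-t-1}$ members.
A family \textit{avoids} a set $L$ of integers if $|F\cap G|\notin L$ for all its members $F,G$, equal or not.
By $[a,b]$ we mean an interval of integers.

\subsection{Independence numbers of \texorpdfstring{$K(n,k,t)$}{K(n,k,t)} and \texorpdfstring{$J(n,k,t)$}{J(n,k,t)}}

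For Kneser graphs everything is known. Erd\H{o}s, Ko and Rado~\cite{EKR} showed that stars are optimal for large $n$, Wilson~\cite{W} proved this for all $n\geq(t+2)(k-t)$, and Ahlswede and Khachatrian~\cite{AK} settled the remaining cases.

The problem of finding $\alpha[J(n,k,t)]$ is due to Erd\H{o}s and S\'os~\cite{E} and is open in general (see~\cite{KS} for a recent account).
Frankl~\cite{F} treated $t=1$ for large $n$. The two classical results for arbitrary $t$ are the following.

\begin{theorem}[Frankl--Wilson,~\cite{FW}]
\label{thFW}
If $k\geq 2t+1$ and $k-t$ is a prime power, then $\alpha[J(n,k,t)]\leq\binom{n}{k-t-1}$.
\end{theorem}

\begin{theorem}[Frankl--F\"uredi,~\cite{FF}]
\label{thFF}
If $k\geq 2t+2$ and $n$ is large enough in terms of $k$, then
\begin{equation}
\label{star}
\alpha[J(n,k,t)]=\binom{n-t-1}{k-t-1}.
\end{equation}
\end{theorem}

Let $n_0(k,t)$ be the least number such that~\eqref{star} holds for all $n\geq n_0(k,t)$.

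\subsection{Known facts about the threshold \texorpdfstring{$n_0(k,t)$}{n0(k,t)}}

The proof of Theorem~\ref{thFF} relies on F\"uredi's theorem on homogeneous subfamilies~\cite{Fu}, which loses a factor doubly exponential in $k$.
Janzer, Jin, Sudakov and Wu~\cite{JJSW} showed that this loss cannot be removed from F\"uredi's theorem, and found a single-exponential substitute.

For fixed $t$ and large $k$ the threshold is linear in $k$, by the work of Keller and Lifshitz~\cite{KL} and of Ellis, Keller and Lifshitz~\cite{EKL}.
Kupavskii and Noskov~\cite{KN} proved an asymptotic result on the more general sunflower problem. There $n/k$ is polynomial in $t$, but $n$ must also be large in terms of $t$.
The strongest exact result for growing $t$ that we are aware of comes from spread approximations.

\begin{theorem}[Kupavskii--Zakharov,~\cite{KZ}]
\label{thKZ}
Let $0<b<1/2$, $a>1+2b$ and $k>k_0(a,b)$. Then~\eqref{star} holds for $t+1=\lceil k^b\rceil$ and $n=\lceil k^a\rceil$.
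\end{theorem}

For larger $t$ and polynomial $n$ there are Theorem~\ref{thFW} and the density estimates of Frankl and R\"odl~\cite{FR} and of Dodos and Karamanlis~\cite{DK}. None of them gives~\eqref{star}.

\subsection{Results}

\begin{theorem}
\label{main}
Suppose that $t\geq1$, $k-2t\geq 500k^{3/4}$ and $n\geq k^{100k/(k-2t)}$. Then
\[
\alpha[J(n,k,t)]=\binom{n-t-1}{k-t-1},
\]
and every independent set of this size is a star.
\end{theorem}

There is no arithmetic condition on $k-t$. It follows that the threshold is polynomial for every ratio $t/k$ below $1/2$.

\begin{corollary}
\label{poly}
For every $\varepsilon>0$ there is $c$ such that $n_0(k,t)\leq k^{c}$ whenever $k\geq 2t+2$ and $1\leq t\leq(1/2-\varepsilon)k$.
If moreover $k\geq(250/\varepsilon)^4$, then~\eqref{star} holds for all $n\geq k^{50/\varepsilon}$.
\end{corollary}

The constant $1/2$ cannot be increased, see Example~\ref{exRS}.
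We do not obtain the optimal exponent, and for $t<\sqrt k$ the exponent in Theorem~\ref{thKZ} is better than ours.
The strip $k-2t<500k^{3/4}$ also remains open.

Theorem~\ref{main} follows from a stability result, which we prove for any forbidden interval.

\begin{theorem}
\label{stab}
Let $1\leq l\leq t$ and $\Delta:=k-t-l$. Suppose that $\Delta\geq 500k^{3/4}$ and $n\geq k^{100k/\Delta}$.
If $I\subset\binom{[n]}{k}$ avoids $[l,t]$ and $|I|\geq(1-n^{-1/3})\binom{n-t-1}{k-t-1}$, then there is a star $\mathcal S$ with
\[
|I\setminus\mathcal S|\leq\tfrac12|\mathcal S\setminus I|.
\]
\end{theorem}

The plan comes from the work of Cherkashin and Kiselev~\cite{CK} on $\{0,\pm1\}$-vectors with one forbidden scalar product.
They average over subgraphs on which the single forbidden value acts as a Kneser-type condition.
This condition bounds the ``tight'' part of an independent set, and each exceptional ``wide'' piece is paid for by the many gaps it forces in the tight part.

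Their subgraphs come from a fixed Reed--Solomon code, and the argument needs exponentially large $n$.
Here the subfamilies are built from the independent set itself, one point at a time, and each point lengthens the forbidden interval by one.
Lengthening a forbidden interval is an idea of Frankl and R\"odl~\cite{FR}.
Kernels, own subsets and the final use of the Kruskal--Katona theorem belong to the delta-system method~\cite{DEF,Fu,FF}.
The new ingredients are Lemmas~\ref{rough} and~\ref{wide}, which replace F\"uredi's theorem.

\paragraph{Structure of the paper.}
Section~\ref{tools} collects facts on sunflowers, averaging, shadows and divisible intersections.
The examples of Section~\ref{examples} show the limits of the results.
The proofs are in Section~\ref{proofs}. Section~\ref{small} removes the need for very large $k$ when $k\geq 12t+20$, and Section~\ref{open} lists open questions.

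\section{Tools}
\label{tools}

In this section and in Section~\ref{proofs} we assume that $k\geq32$ and $n\geq k^{100}$; both follow from the hypotheses of Theorem~\ref{stab}.
All families consist of subsets of $[n]$ and are $m$-uniform for some $m\leq k$.
We write $F-x$ and $F+x$ for deleting and adding a point.

\subsection{Sunflowers and kernels}

A \textit{sunflower} with \textit{core} $K$ is a collection of distinct sets, any two of which meet exactly in $K$. Their parts outside $K$ are the \textit{petals}.

\begin{theorem}[Erd\H{o}s--Rado,~\cite{ER}]
\label{thER}
Any family of more than $m!\,k^m$ sets of size $m$ contains a sunflower with $k+1$ petals.
\end{theorem}

A \textit{kernel} of $\mathcal A$ is the core of a sunflower formed by $k+1$ members of $\mathcal A$.
A kernel $K\subset F$ is \textit{maximal in} $F$ if no larger kernel $K'$ satisfies $K\subset K'\subset F$.

\begin{lemma}
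\label{kernels}
Let $\mathcal A$ be $m$-uniform.
\begin{itemize}
\item[(i)] The intersection of two kernels, equal or not, is the intersection of two members. So if $\mathcal A$ avoids $L$, then its kernels avoid $L$.
\item[(ii)] For every set $B$, at most $k^{2(m-|B|)}$ members $F\supset B$ contain no kernel $K\supset B$.
\item[(iii)] A kernel of size $m-r$ is maximal in at most $nk^{2r}$ members.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given kernels $K$ and $K'$, choose a member $F\supset K$ whose petal misses $K'$, and then a member $F'\supset K'$ whose petal misses $F$. Then $F\cap F'=K\cap K'$.

(ii) No $k+1$ of these members form a sunflower. Apply Theorem~\ref{thER} to the sets $F\setminus B$.

(iii) If $K$ is the kernel, apply (ii) to $B=K+x$ for every $x\notin K$.
\end{proof}

\subsection{Averaging}

Ordinary pairwise intersections behave like kernels after passing to a random subfamily.
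This plays the role of the simple hypergraphs of~\cite{CK}: it rules out accidental common points.

\begin{lemma}
\label{thin}
Let $\mathcal A$ be an $m$-uniform family avoiding $L$, and let $r\geq1$. Let $\mathcal K$ be a family of $(m-r)$-sets, each of which is the intersection of two members of $\mathcal A$.
Then some $\mathcal K'\subset\mathcal K$ avoids $L$ and satisfies $|\mathcal K|\leq 3(2k)^{2r}|\mathcal K'|$.
\end{lemma}

\begin{proof}
Write each $K\in\mathcal K$ as $F_K\cap G_K$. Color the points independently: red with probability $\frac1{2k}$, blue with probability $\frac1{2k}$, and white otherwise.
Keep $K$ if $K$ is white, $F_K\setminus K$ is red and $G_K\setminus K$ is blue.
This has probability at least $(1-1/k)^{k-1}(2k)^{-2r}>\frac13(2k)^{-2r}$, so some coloring keeps enough sets.
If $K$ and $K'$ are kept, then $K\cap K'=F_K\cap G_{K'}$.
\end{proof}

\subsection{Shadows}

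Let $\partial_j\mathcal A$ and $\partial_{\leq j}\mathcal A$ be the families of subsets of members of $\mathcal A$ of size $j$ and of size at most $j$, respectively.
For an $m$-uniform family and $j\leq m$, direct counting gives
\begin{equation}
\label{shadows}
|\partial_{\leq j}\mathcal A|\leq 2^k|\partial_j\mathcal A|,
\qquad
(j+s)!\,|\partial_{j+s}\mathcal A|\leq j!\,|\partial_j\mathcal A|\,n^s .
\end{equation}

\begin{theorem}[Kruskal--Katona, in the form of Lov\'asz~\cite{L}]
If a $d$-uniform family $\mathcal D$ has $\binom xd$ members, where $x\geq d$ is real, then $|\partial_l\mathcal D|\geq\binom xl$ for $1\leq l\leq d$.
\end{theorem}

The geometric mean of $x,x-1,\dots,x-j+1$ decreases with $j$. Hence for $1\leq l\leq d\leq m$
\begin{equation}
\label{KK}
d!\,|\partial_d\mathcal A|\leq\bigl(l!\,|\partial_l\mathcal A|\bigr)^{d/l}.
\end{equation}

\subsection{Families with divisible intersections}

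The next lemma is a form of Berlekamp's eventown argument~\cite{B}.

\begin{lemma}
\label{even}
Let $C_1,\dots,C_q$ be subsets of an $m$-set, $q>m/2$, each having a point that lies in none of the others.
Then for every prime $p$ there are $i,j$, possibly equal, such that $p\nmid|C_i\cup C_j|$.
\end{lemma}

\begin{proof}
Otherwise $p$ divides all $|C_i|$ and all $|C_i\cap C_j|$.
The indicator vectors are linearly independent, so they span a $q$-dimensional subspace of $\mathbb F_p^m$ lying in its own orthogonal complement. This forces $q\leq m/2$.
\end{proof}

\section{Examples}
\label{examples}

All three constructions are well known. The first shows that the threshold is at least quadratic in $k$ when $t$ is proportional to $k$.

\begin{example}
\label{exFr}
For $k\geq 2t+2$ we have $n_0(k,t)\geq(t+2)(k-t)$.
\end{example}

\begin{proof}
The $k$-sets with at least $t+2$ points in $[t+3]$ form an independent set.
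Compared with the star on $[t+1]$, it gains $(t+1)\binom{n-t-3}{k-t-2}$ members and loses $\binom{n-t-3}{k-t-1}$.
The gain is larger for $k<n<(t+2)(k-t)$.
\end{proof}

\begin{example}
\label{exRS}
If $t<k\leq 2t$ and $n\geq2k^2$, then $\alpha[J(n,k,t)]\geq(n/2k)^t$. So~\eqref{star} fails for all large $n$.
\end{example}

\begin{proof}
Take a prime $p$ with $n/2k\leq p\leq n/k$, and a $k$-set $X\subset\mathbb F_p$.
The graphs over $X$ of the polynomials of degree less than $t$ are $p^t$ subsets of $X\times\mathbb F_p$, and any two share fewer than $t$ points.
A star has only $O(n^{t-1})$ members.
\end{proof}

\begin{example}
\label{exPairs}
If $t$ is odd and $k=2t+2$, then $J(n,k,t)$ has an independent set of size $\binom{\lfloor n/2\rfloor}{t+1}$ in which no two members share $k-1$ points.
\end{example}

\begin{proof}
Fix $\lfloor n/2\rfloor$ disjoint pairs and take all unions of $t+1$ of them. All intersections are even.
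\end{proof}

This family has the same order of magnitude as a star. Parity obstacles of this kind are the reason we need Lemma~\ref{even}.

\section{Proofs}
\label{proofs}

We first prove a rough bound with a large error factor (Lemma~\ref{rough}).
Then an induction on the size of the sets shows that this factor is damped by a power of $n$ for every unit of $\Delta$ (Lemma~\ref{wide}).

\subsection{A long forbidden interval}

\begin{lemma}
\label{long}
Let $M\geq1$, $a\geq0$ and $b\geq a+M$. If an $m$-uniform family $\mathcal A$ avoids $[a,b]$, then
\[
|\mathcal A|\leq k^{3m}\,n^{m/M+e}\,|\partial_{\leq a}\mathcal A|,\qquad\mbox{where } e=\max\{0,m-a-b-1\}.
\]
\end{lemma}

\begin{proof}
We use induction on $m$. Denote the right-hand side by $U$. We may assume that $\mathcal A$ is nonempty and $m>a$.
By Lemma~\ref{kernels}(ii), at most $k^{2m}\leq U/k$ members contain no kernel.
In every other member choose a maximal kernel, and let $\mathcal A_r$ consist of the members for which it has size $m-r$.
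It suffices to show that $|\mathcal A_r|\leq k^{-r}U$ for all $r\geq1$.

Let $r>M$. The kernels of size $m-r$ avoid $[a,b]$, so Lemma~\ref{kernels}(iii) and induction give
\[
|\mathcal A_r|\leq nk^{2r}\cdot k^{3(m-r)}n^{(m-r)/M+e}|\partial_{\leq a}\mathcal A|\leq k^{-r}U.
\]

Let $r\leq M$. For an $r$-set $D$, let $\mathcal K_D$ consist of the kernels $K$ of size $m-r$ with $K\cup D\in\mathcal A$. Then $|\mathcal A_r|\leq\sum_D|\mathcal K_D|$.
The family $\mathcal K_D$ avoids $[a,b]$ because it consists of kernels, and it avoids $[a-r,b-r]$ because of the common extension $D$. So it avoids $[a-r,b]$.

If $r\leq a$, induction applies to $\mathcal K_D$ with the same value of $e$.
Since $\sum_D|\partial_{\leq a-r}\mathcal K_D|\leq k^r|\partial_{\leq a}\mathcal A|$, we get $|\mathcal A_r|\leq k^{-2r}U$.

If $r>a$, every member of $\mathcal K_D$ shares at least $b+1$ points with a fixed one, so $|\mathcal K_D|\leq2^{m-r}n^{m-r-b-1}$.
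At most $n^{r-a}|\partial_a\mathcal A|$ of the families $\mathcal K_D$ are nonempty, and again $|\mathcal A_r|\leq k^{-r}U$.
\end{proof}

\subsection{An arbitrary forbidden interval}

\begin{lemma}
\label{three}
Let $\mathcal A$ be a nonempty $m$-uniform family avoiding $L$, let $M\geq2$ be an integer, and let $p$ be a prime. Then one of the following holds:
\begin{itemize}
\item[(a)] $|\mathcal A|\leq k^{3k}|\partial_{\leq m/2}\mathcal A|$;
\item[(b)] for some $r>M$ there is $\mathcal A'\subset\partial_{m-r}\mathcal A$ avoiding $L$, with $|\mathcal A|\leq nk^{3r}|\mathcal A'|$;
\item[(c)] for some $r\leq2M$ not divisible by $p$ there is $\mathcal A'\subset\partial_{m-r}\mathcal A$ avoiding $L\cup(L-r)$, with $|\mathcal A|\leq n^{7M}|\mathcal A'|$.
\end{itemize}
\end{lemma}

\begin{proof}
For $F\in\mathcal A$ choose an inclusion-minimal $B\subset F$ that lies in no kernel contained in $F$. Such a set exists, since $F$ itself lies in no kernel.
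Give $F$ type (a) if $|B|\leq m/2$.

Otherwise, for every $x\in B$ choose a kernel $K_x\supset B-x$ that is maximal in $F$, and put $C_x:=F\setminus K_x$. Then $C_x\cap B=\{x\}$.
Give $F$ type (b) if some $|C_x|>M$, and type (c) if not.
One of the types contains at least a third of $\mathcal A$.

By Lemma~\ref{kernels}(ii), each set $B$ is chosen by at most $k^{2m}$ members. So type (a) leads to (a).

For type (b), there is $r>M$ such that at least $|\mathcal A|/3k$ members have a maximal kernel of size $m-r$. Let $\mathcal A'$ consist of these kernels.
By Lemma~\ref{kernels}, it avoids $L$ and $|\mathcal A|\leq3k\cdot nk^{2r}|\mathcal A'|\leq nk^{3r}|\mathcal A'|$.

Let $F$ have type (c). Lemma~\ref{even} gives $x,y\in B$ such that $r:=|C_x\cup C_y|\leq 2M$ is not divisible by $p$.
Put $Z:=K_x\cap K_y$, so that $|Z|=m-r$. By Lemma~\ref{kernels}(i) there are disjoint $r$-sets $P,P'$ with $Z\cup P,\,Z\cup P'\in\mathcal A$.
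There are at most $2n^{6M}$ possible triples $(F\setminus Z,P,P')$.
Fix the most frequent one and let $\mathcal A'$ consist of the corresponding sets $Z$. Then $|\mathcal A|\leq6n^{6M}|\mathcal A'|\leq n^{7M}|\mathcal A'|$.
For $Z,Z'\in\mathcal A'$ we have
\[
|(Z\cup P)\cap(Z'\cup P')|=|Z\cap Z'|,\qquad |(Z\cup P)\cap(Z'\cup P)|=|Z\cap Z'|+r,
\]
so $\mathcal A'$ avoids $L\cup(L-r)$.
\end{proof}

\begin{lemma}
\label{rough}
Put $E:=40k^{3/4}$. Let $0\leq u\leq t$ and $m\leq u+t+1$. If an $m$-uniform family $\mathcal A$ avoids $[u,t]$, then
\[
|\mathcal A|\leq k^{6k}n^{E}|\partial_{\leq u}\mathcal A|.
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal A$ is nonempty. Put $M:=\lfloor k^{1/4}\rfloor\geq2$, so that $k/M\leq2k^{3/4}$.
If $t-u\geq M$, apply Lemma~\ref{long}. If $t\leq5M^2$, then $|\mathcal A|\leq n^m\leq n^{11M^2}$.
From now on $t-u<M$ and $t>5M^2$.

Apply Lemma~\ref{three} repeatedly. Stop in case (a), and pass to $\mathcal A'$ in cases (b) and (c); call $r$ the \textit{length} of the step.
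The lengths add up to at most $k$, so the process is finite.
The current family consists of subsets of members of $\mathcal A$. It avoids $[u-\sigma,t-\sigma]$ whenever $\sigma$ is the total length of some of the (c)-steps made so far.

The primes are chosen in two phases. In the first phase take $p=2$ until $3M$ of the (c)-steps have the same length $g$.
There are $M$ possible lengths, so this takes at most $3M^2$ such steps.

In the second phase let $\Sigma\subset\mathbb Z_g$ be the set of subset sums of the lengths of the (c)-steps of this phase; initially $\Sigma=\{0\}$.
While $\Sigma\neq\mathbb Z_g$, the shifts preserving $\Sigma$ form a proper subgroup of $\mathbb Z_g$. So they are all divisible by some prime $p\mid g$, and we use this prime.
The next (c)-step replaces $\Sigma$ by the strictly larger set $\Sigma\cup(\Sigma+r)$.
Stop when $\Sigma=\mathbb Z_g$, which takes at most $g-1$ such steps.

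Altogether there are at most $4M^2$ steps of type (c) and at most $k/M$ steps of type (b). Hence the final family $\mathcal A^*$ satisfies
\begin{equation}
\label{loss}
|\mathcal A|\leq k^{3k}n^{k/M+28M^3}|\mathcal A^*|.
\end{equation}

Suppose that we stopped in case (a). As $m/2\leq u+M/2$, we get $|\mathcal A^*|\leq k^{3k}n^M|\partial_{\leq u}\mathcal A|$.

Suppose that both phases were completed, and put $z:=2Mg\leq4M^2$.
Every residue modulo $g$ is attained by a subset sum of the second phase, and these sums are at most $z$.
Adding at most $3M$ copies of $g$, we obtain every integer in $[z,z+M]$.
So $\mathcal A^*$ avoids $[a,b]$, where $a:=\max\{0,u-z-M\}$ and $b:=t-z$.
Here $b\geq a+M$ and $m-a-b-1\leq2z+M\leq9M^2$. By Lemma~\ref{long},
\[
|\mathcal A^*|\leq k^{3k}n^{k/M+9M^2}|\partial_{\leq u}\mathcal A|.
\]
In both cases~\eqref{loss} gives the claim, because $2k/M+28M^3+9M^2\leq E$.
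\end{proof}

\subsection{Tight and wide members}

In this subsection $t$ is fixed. A subset of $F\in\mathcal A$ is an \textit{own subset} if no other member of $\mathcal A$ contains it.

\begin{definition}
Let $0\leq u\leq t$ and $s\geq0$. A \emph{$(u,s)$-family} is a family $\mathcal A$ of sets of size $m=t+u+s+1\leq k$ that avoids $[u,t]$.
A member is \emph{tight} if it has an own subset of size $u+s$, and \emph{wide} otherwise. Put
\[
\Phi(\mathcal A):=\frac{u!\,|\partial_u\mathcal A|\,n^s}{(u+s)!}.
\]
\end{definition}

By~\eqref{shadows}, the number of tight members is at most
\begin{equation}
\label{tight}
|\partial_{u+s}\mathcal A|\leq\Phi(\mathcal A).
\end{equation}

Call an $(m-1)$-set \textit{thick} if it is a kernel, that is, if it lies in more than $k$ members. For $F\in\mathcal A$ put
\[
B(F):=\{x\in F: F-x\mbox{ is thick}\}.
\]
Every own subset of $F$ contains $B(F)$. Call $F$ \textit{loose} if $B(F)$ is not an own subset of $F$. Finally, put
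\[
\gamma:=\frac{72k^4}{\sqrt n}<1,\qquad \Gamma:=k^{9k}n^{E+1},\qquad
\beta(u,s):=\begin{cases}\gamma&\mbox{ if }u=0,\\ \gamma+\Gamma\gamma^s&\mbox{ if }u\geq1.\end{cases}
\]

\begin{lemma}
\label{wide}
A $(u,s)$-family $\mathcal A$ has at most $\beta(u,s)\Phi(\mathcal A)$ wide members. If $s\geq1$, it also has at most $\beta(u,s)\Phi(\mathcal A)$ loose members.
\end{lemma}

\begin{proof}
We use induction on $m$. Assume that $\mathcal A$ is nonempty, and write $\beta=\beta(u,s)$ and $\Phi=\Phi(\mathcal A)$.

If $s=u=0$, then $\mathcal A$ has only one member, and it is tight.
If $s=0$ and $u\geq1$, then $|\mathcal A|\leq\Gamma\Phi$ by Lemma~\ref{rough} and~\eqref{shadows}. So let $s\geq1$.

Let $1\leq r\leq s$, and let $\mathcal K\subset\partial_{m-r}\mathcal A$ avoid $[u,t]$. This is a $(u,s-r)$-family with $\Phi(\mathcal K)\leq(k/n)^r\Phi$.
Since $\gamma^r(1+\beta(u,s-r))\leq2\beta$, induction and~\eqref{tight} give
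\begin{equation}
\label{lower}
|\mathcal K|\leq2\beta\Phi\left(\frac{k}{\gamma n}\right)^r .
\end{equation}

\medskip\noindent\textit{Loose members.}
For a loose $F$, choose a member $G\neq F$ containing $B(F)$ with $|F\cap G|$ as large as possible. Put $K:=F\cap G$ and $r:=m-|K|$.
If $r=1$, then $K$ is not thick, because it contains $B(F)$. So at most $k$ members choose this $K$.
If $r\geq2$, then $K+x$ is an own subset of $F$ for every $x\in F\setminus K$. So at most $n$ members choose this $K$.
In both cases the number is at most $n^{r/2}$.

For each $r$, apply Lemma~\ref{thin} to the chosen sets of size $m-r$. If $r\leq s$, then by~\eqref{lower} the number of loose members with this $r$ is at most
\[
(12k^2\sqrt n)^r\cdot2\beta\Phi\left(\frac{k}{\gamma n}\right)^r=\frac{2\beta\Phi}{(6k)^r}.
\]
The values $r>s$ occur only for $u\geq1$, since for $u=0$ we have $|K|\geq t+1$.
For them $m-r\leq u+t$, and we use Lemma~\ref{rough} in place of~\eqref{lower}. Together they account for at most
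\[
k\cdot n\cdot3(2k)^{2k}\cdot k^{6k}n^E\cdot2^k|\partial_u\mathcal A|\leq\Gamma|\partial_u\mathcal A|\leq\Gamma\left(\frac kn\right)^s\Phi\leq\frac{\beta\Phi}{6k}
\]
members. Summing over $r$, we get
\begin{equation}
\label{loose}
\#\{\mbox{loose members}\}\leq\frac{4\beta\Phi}{6k}.
\end{equation}

\medskip\noindent\textit{Lengthening the interval.}
For a point $x$ put
\[
\mathcal A_x:=\{F-x:F\in\mathcal A,\ x\in B(F)\}.
\]
This family consists of kernels, so it avoids $[u,t]$. Because of the common extension $x$, it also avoids $[u-1,t-1]$.
Thus it is a $(u-1,s)$-family if $u\geq1$, and a $(0,s-1)$-family if $u=0$. In both cases
\[
\sum_x\Phi(\mathcal A_x)\leq(u+s)\Phi.
\]
For $u\geq1$ this follows from $\sum_x|\partial_{u-1}\mathcal A_x|\leq u|\partial_u\mathcal A|$. For $u=0$ each of the $n$ terms is at most $n^{s-1}/(s-1)!$.
By induction, the families $\mathcal A_x$ have at most $(u+s)\beta\Phi$ wide members in total.

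\medskip\noindent\textit{Wide members that are not loose.}
Let $\mathcal W$ be the family of these members. For $F\in\mathcal W$ the set $B(F)$ is an own subset, so $|B(F)|\geq u+s+1$.
Consider the pairs $(F,x)$ with $F\in\mathcal W$ and $x\in B(F)$.
Call a pair \textit{bad} if, for some $y\in B(F)-x$, the set $F-x-y$ is an own subset of $F-x$ in $\mathcal A_x$.

A bad pair is determined by the thick set $F-y$ and its point $x$. The thick sets avoid $[u,t]$, so by~\eqref{lower} the number of bad pairs is at most
\[
k\cdot2\beta\Phi\,\frac{k}{\gamma n}\leq\frac{2\beta\Phi}{6k}.
\]
If $(F,x)$ is not bad, then every own subset of $F-x$ in $\mathcal A_x$ contains $B(F)-x$, and so has at least $u+s$ points.
A tight member of $\mathcal A_x$ has an own subset of size $u+s-1$. Therefore $F-x$ is wide in $\mathcal A_x$. Counting the pairs gives
\[
(u+s+1)|\mathcal W|\leq(u+s)\beta\Phi+\frac{2\beta\Phi}{6k}.
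\]
As $u+s+1\leq k$, we obtain $|\mathcal W|\leq\left(1-\frac1k+\frac2{6k}\right)\beta\Phi$. Adding~\eqref{loose}, we find at most $\beta\Phi$ wide members.
\end{proof}

\subsection{Proof of Theorem~\ref{stab}}

Put
\[
s:=\Delta-1,\qquad d:=k-t-1=l+s,\qquad N:=\frac{n^d}{d!},\qquad\delta:=n^{-1/3}.
\]
The hypothesis on $\Delta$ gives
\begin{equation}
\label{gap}
\Delta\geq10(E+1).
\end{equation}
Together with $n\geq k^{100k/\Delta}$ this implies $\Gamma\leq n^{\Delta/5}$. Also $\gamma\leq\delta/2$, so $\Gamma\gamma^{s-2}\leq n^{\Delta/5-(\Delta-3)/3}\leq1$. Hence
\[
\beta(l,s)\leq\beta(l,s-1)\leq2\gamma\leq\delta.
\]
The family $I$ is an $(l,s)$-family with $\Phi(I)\leq N$. A star has between $(1-k^2/n)N$ and $N$ members, so $|I|\geq(1-2\delta)N$.

\paragraph{Finding the star.}
Call $F\in I$ \textit{regular} if $B(F)$ is an own subset of size exactly $d$.
Any other member is loose, or has an own subset of size less than $d$, or has $|B(F)|>d$ and is therefore wide.
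Each of these three classes has at most $\delta N$ members, by Lemma~\ref{wide} and by $\sum_{i<d}\binom ni\leq d^2N/n$.
So the number $R$ of regular members is at least $(1-5\delta)N$.

The thick sets of $I$ form an $(l,s-1)$-family. By Lemma~\ref{wide} and~\eqref{tight} there are at most $(1+\delta)dN/n$ of them.
Let $c(Z)$ be the number of regular members containing a thick set $Z$. Then $\sum c(Z)=dR$, and the Cauchy--Schwarz inequality gives
\[
\sum_Z c(Z)^2\geq\frac{(1-5\delta)^2}{1+\delta}\,dnN\geq(1-11\delta)\,dnN.
\]
So there are at least $(1-11\delta)dnN$ triples $(F,x,y)$ with $F$ regular, $x\in B(F)$ and $F-x+y\in I$, where $y=x$ is allowed.

For a sequence $v\in[n]^d$ let $\bar v$ be the set of its entries. If $\bar v=B(F)$ for a regular $F$, which is then unique, put $T(v):=F\setminus\bar v$.
Thus $T(v)$ is a $(t+1)$-set, defined for at least a $1-5\delta$ fraction of all sequences.

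Fix $i\leq d$, take $v$ uniformly at random, and let $v'$ be obtained by resampling its $i$-th entry.
Each triple above gives $(d-1)!$ of the $n^{d+1}$ pairs $(v,v')$. So with probability at least $1-11\delta$ the set $T(v)$ is defined and $T(v)\cup\bar v'\in I$.
If in addition $T(v')$ is defined, then only one member of $I$ contains $\bar v'$, and so $T(v')=T(v)$.
Hence $T(v)$ and $T(v')$ are defined and equal with probability at least $1-16\delta$.

Now resample all $d$ entries one after another. We see that two independent sequences have the same defined value with probability at least $1-16k\delta$.
So some value $T$ is taken with probability at least $1-16k\delta$. Let $\mathcal S$ be the star on $T$. Then $|I\cap\mathcal S|\geq(1-16k\delta)N$, and
\[
\xi:=\frac{|\mathcal S\setminus I|}{|\mathcal S|}\leq16k\delta.
\]

\paragraph{Members outside the star force gaps in it.}
Put $\mathcal B:=I\setminus\mathcal S$, $V:=[n]\setminus T$ and $\mu:=l!\,|\partial_l\mathcal B|/n^l$. We claim that
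\begin{equation}
\label{gaps}
\mu\leq k\xi.
\end{equation}

For $G\in\mathcal B$ put $j(G):=\max\{0,l-|G\cap T|\}$. Since $T\not\subset G$, we have $|G\cap T|+j(G)\in[l,t]$.
For $0\leq j\leq l$, let $\mathcal J_j$ consist of the $j$-subsets of $V$ that lie in some $G\in\mathcal B$ with $j(G)=j$.

Choose a uniformly random $j$-set $X\subset V$, and extend it to a uniformly random $d$-set $Y\subset V$.
Suppose that $X\in\mathcal J_j$, and fix a corresponding $G$. With conditional probability at least $1-k^2/(n-k)\geq1/2$ we have $Y\cap G=X$.
In that case $|(T\cup Y)\cap G|\in[l,t]$, so $T\cup Y\notin I$. Therefore $|\mathcal J_j|\leq2\xi\binom{|V|}{j}$.

The number $\mu$ is the probability that a random sequence in $[n]^l$ consists of distinct points of some $G\in\mathcal B$.
Such a sequence has at least $j=j(G)$ entries in $V$, and the first $j$ of them form a member of $\mathcal J_j$.
For each $j$, conditioning on which entries lie in $V$ shows that this has probability at most $j!\,|\mathcal J_j|/|V|^j\leq2\xi$.
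So $\mu\leq2(l+1)\xi\leq k\xi$, which is~\eqref{gaps}.

\paragraph{Comparison.}
The family $\mathcal B$ is itself an $(l,s)$-family, with $\Phi(\mathcal B)=\mu N$.
By~\eqref{KK} it has at most $|\partial_d\mathcal B|\leq\mu^{d/l}N$ tight members, and by Lemma~\ref{wide} it has at most $\delta\mu N$ wide members. Thus
\[
|\mathcal B|\leq(\mu^{s/l}+\delta)\,\mu N.
\]
By~\eqref{gaps} we have $\mu\leq16k^2\delta\leq n^{-1/4}$. Since $s\geq\Delta/2$ and $l\leq k/2$, this gives $\mu^{s/l}\leq n^{-\Delta/(4k)}\leq k^{-25}$. Using~\eqref{gaps} once more,
\[
|\mathcal B|\leq(k^{-25}+\delta)\,k\xi N\leq\frac{\xi N}4\leq\frac{\xi|\mathcal S|}{2}=\frac12|\mathcal S\setminus I|.
\]
This proves the theorem.\qed

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{poly}}

Let $I$ be an independent set of $J(n,k,t)$ that is at least as large as a star. Theorem~\ref{stab} with $l=t$ gives a star $\mathcal S$ such that
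\[
|\mathcal S|\leq|I|=|\mathcal S|-|\mathcal S\setminus I|+|I\setminus\mathcal S|\leq|\mathcal S|-\tfrac12|\mathcal S\setminus I|.
\]
So $\mathcal S\setminus I$ is empty, and then so is $I\setminus\mathcal S$. This proves Theorem~\ref{main}.

If $t\leq(1/2-\varepsilon)k$ and $k\geq(250/\varepsilon)^4$, then $k-2t\geq2\varepsilon k\geq500k^{3/4}$ and $100k/(k-2t)\leq50/\varepsilon$. So Theorem~\ref{main} applies.
The finitely many remaining pairs $(k,t)$ are covered by Theorem~\ref{thFF} after increasing $c$.\qed

\section{The case \texorpdfstring{$k\geq12t+20$}{k >= 12t+20}}
\label{small}

The hypothesis of Theorem~\ref{main} forces $k$ to be very large. When $t$ is a small fraction of $k$ this is unnecessary, and Lemmas~\ref{long}--\ref{rough} can be skipped.

\begin{proposition}
Let $t\geq1$, $k\geq12t+20$ and $n\geq k^{120}$. Then~\eqref{star} holds, and only stars are extremal.
\end{proposition}

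\begin{proof}
An $m$-uniform family with $m\leq u+t+1$ trivially satisfies $|\mathcal A|\leq n^{t+1}|\partial_{\leq u}\mathcal A|$.
So Lemma~\ref{rough}, and with it Lemma~\ref{wide}, also holds for $E=t+1$.
The proof of Theorem~\ref{stab} uses the bound $\Delta\geq500k^{3/4}$ only through $k\geq32$ and~\eqref{gap}.
Both hold for $l=t$ and the new value of $E$. Finally, $100k/(k-2t)\leq120$.
\end{proof}

\section{Open questions}
\label{open}

\paragraph{The exact threshold.}
For $t$ proportional to $k$ and below $(1/2-\varepsilon)k$, Example~\ref{exFr} and Corollary~\ref{poly} place $n_0(k,t)$ between two powers of $k$. We expect the lower bound to be the truth.

\begin{conjecture}
If $t\leq(1/2-\varepsilon)k$ and $k>k_0(\varepsilon)$, then $n_0(k,t)=(t+2)(k-t)$.
\end{conjecture}

A first step would be an exponent that does not depend on $\varepsilon$. The main obstacle in our argument is the factor $k^{6k}$ in Lemma~\ref{rough}.

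\paragraph{Values of $k$ close to $2t$.}
Is $n_0(k,t)$ bounded by one polynomial in $k$ for all $k\geq2t+2$?
At $k=2t+2$ our approach needs a new ingredient, since every member of the family in Example~\ref{exPairs} is loose.

\paragraph{Composite differences.}
Theorem~\ref{main} shows that, in its range, the bound of Theorem~\ref{thFW} does not require $k-t$ to be a prime power. Does that bound hold for all $n$ and all $k\geq2t+1$?

\end{document}
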